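\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Rop}{Rop}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dist}{dist}

\title[Gordian unknots from twisted splices]
{Twisted splices give Gordian unknots\\ for stiff rope and for O'Hara's energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By folding a loop and twisting three of its strands together, we construct
unknots that cannot be untangled in any sufficiently stiff rope, even if the rope may
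lengthen by a fixed amount. The same construction gives stable non-circular unknots
for thin elastic wire and for O'Hara's energy $E^\alpha$ with $\alpha$ near~$3$, so
no descent method for these energies untangles every unknot. In each model, every
knot type has arbitrarily many mutually inaccessible stable states as the parameter
approaches its limit.
\end{abstract}

\maketitle

\section{Introduction}

The Gordian unknot problem asks whether an unknotted loop of rope can always be moved to
a round circle without making it longer or thinner. More generally, one asks whether a
given knot energy can untangle every unknot by descent. Freedman, He and Wang~\cite{fhw}
raised this question for the M\"obius energy. Part of its appeal comes from Hatcher's
theorem~\cite{hatcher} that the space of unknots retracts to the round circles: one
would like to realize the retraction by a gradient flow.

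To make the problem precise, let $\tau$ be the thickness of a knot, that is, twice the
infimal radius of a circle through three of its points~\cite{gm}. Ropelength is length
divided by thickness. Its global minimizers exist in every knot type~\cite{cks}, and
Denne, Diao and Sullivan~\cite{dds} showed that a nontrivial knot needs ropelength at
least $15.66$. The Gordian problem is about local minimizers, where the knot type
gives no lower bound at all.

Real rope also has a least bending radius. This is included in the model of Buck and
Rawdon~\cite{br} and of Cantarella, Fu, Kusner and Sullivan~\cite{cfks}. Taking that
radius as the unit, a rope of diameter $\eps$ is a knot with curvature at most~$1$ and
thickness at least~$\eps$. The case $\eps=2$ is the completely flexible rope
of~\cite{dds}, and small $\eps$ describes stiff rope. Two other standard models are
elastic wire, which minimizes $\int\kappa^2$ while avoiding itself~\cite{gp,grm}, and
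O'Hara's self-repulsive energies~\cite{ohara}
\[
E^\alpha(\gamma)=\iint\Big(\frac1{|\gamma(s)-\gamma(t)|^\alpha}-\frac1{d(s,t)^\alpha}\Big)\,ds\,dt,
\qquad 2\le\alpha<3.
\]
Here $\gamma$ has unit length and $d$ is distance along $\gamma$. The M\"obius energy
is $E^2$.

Piera\'nski, Przyby\l\ and Stasiak~\cite{pps} found a numerical candidate for a Gordian
unknot in flexible rope. The rigorous examples in that model are links: the split link of
Coward and Hass~\cite{ch}, the pair of Kusner and Kusner~\cite{kk}, and the unlinks of
Ayala and Hass~\cite{ah}. The work closest to ours is a preprint of Ayala~\cite{ayala},
which states the existence of Gordian unknots for certain diameters $\eps<2$ comparable
to the bending radius; we do not use it. For the other two models, the circle is the only
stable closed elastica when self-contact is ignored~\cite{ls}, it minimizes
$E^\alpha$~\cite{acfgh}, and for $2<\alpha<3$ Blatt~\cite{blatt} showed that the gradient
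flow of $E^\alpha$ plus a multiple of length converges to a critical point. As far as we
know, it has been open in both models whether there is a stable unknot other than the
circle.

Here we give one construction that traps unknots in all three models. Take a circle, fold
part of it into a flat Z, and twist the three strands of the Z together many times. The
result is still unknotted, since each full twist can be removed by passing the circle
over one end of the fold. If bending is costly, however, the two ends of the fold swell
into teardrop-shaped loops, and this move becomes expensive. We call the limiting shape,
a circle and two teardrops tangent at one point, a \emph{splice}.

The proof has two halves. Near a splice, the twisting cannot escape, because the legs of
each teardrop stay nearer to the common tangent line than the circle does. Conversely,
a large amount of twisting forces the three strands to be almost tangent somewhere, and
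among curves with such a tangency the splices are exactly the ones of least bending.
Together these facts put an energy barrier around the twisted splices.

We conclude that, for all small $\eps$, there are unknotted ropes of length near $20\pi/3$
that cannot be moved to a circle, and that the extra length needed to free them stays bounded away
from zero as $\eps\to0$. Likewise thin elastic wire, and $E^\alpha$ for all $\alpha$
close to~$3$, have local minimizers that are unknotted but not round. Using more folds we
get arbitrarily many distinct traps in every knot type. These statements are
Theorem~\ref{thm:main} and its corollaries.

We do not settle the problem for completely flexible rope or for the M\"obius energy.
Our thresholds for $\eps$ and $\alpha$ come from compactness and are not explicit.

\section{Definitions and lemmas}

All curves are $C^1$ and parametrized by arclength, with unit tangent $T$ and curvature
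$\kappa=|T'|$. We write $\cC$ for the space of closed curves in $\R^3$ of some fixed
length, with the $C^1$ distance. Our energies will be scale invariant, so we may choose
this length as convenient. A \emph{knot} is an embedded curve in $\cC$. The knots form an
open subset of $\cC$ on which the knot type is locally constant.

We write $\Rop$ for ropelength, and set $\Rop=\infty$ on curves that are not embedded.
It is finite on smooth knots and lower semicontinuous on $\cC$. (See~\cite{cks}; a limit
of knots of bounded ropelength is embedded by \cite[Lemma~3.1]{dds}.)

\begin{definition}
The \emph{bending} of an arc or closed curve of length $\ell$ is measured by
\[
B_\infty:=\ell\,\operatorname{ess\,sup}\kappa
\qquad\text{or}\qquad
B_2:=\Big(\ell\int\kappa^2\,ds\Big)^{1/2}.
\]
Both are infinite if $T$ is not absolutely continuous. Throughout, $q$ denotes $2$ or $\infty$.
\end{definition}

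Thus $B_q/\ell$ is the $q$--mean of the curvature. The functional $B_q$ is scale invariant
and lower semicontinuous, and its sublevel sets in $\cC$ are compact modulo translation.

\begin{lemma}\label{lem:add}
If a curve of finite bending is cut into arcs $\gamma_i$ of lengths $\ell_i$, then its
bending $B_q$ is at least $\sum B_q(\gamma_i)$. Equality holds exactly when the ratios
$B_q(\gamma_i)/\ell_i$ all agree.
\end{lemma}

\begin{proof}
With $\ell=\sum\ell_i$, the number $B_q/\ell$ is the $q$--mean of these ratios with
weights $\ell_i/\ell$. Compare it with their arithmetic mean.
\end{proof}

\begin{definition}
A \emph{loop} is an arc whose two endpoints coincide. It is \emph{regular} if its initial
and final tangent vectors are equal, and \emph{cusped} if they are opposite.
\end{definition}

\begin{lemma}\label{lem:circle}
A regular loop has $B_q\ge2\pi$, with equality only for a round circle.
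\end{lemma}

\begin{proof}
We have $B_q\ge\int\kappa\,ds\ge2\pi$ by Fenchel's theorem. Equality makes the loop a
convex plane curve of constant curvature.
\end{proof}

\section{Energies dominated by bending}

Our three models have a common feature: as a parameter tends to zero, the energy still
forbids self-intersections, but its value on any fixed smooth knot approaches the bending.

\begin{definition}
Let $E_\eps\colon\cC\to[0,\infty]$ be defined for small $\eps>0$ and invariant under
rigid motions. We say that this family is \emph{dominated by $B_q$} if the following hold.
\begin{enumerate}
\item[(E1)] For each $\eps$ and each $c<\infty$, the set $\{E_\eps\le c\}$ consists of
knots and is compact modulo translation.
\item[(E2)] If $\eps_j\to0$ and $E_{\eps_j}(\gamma_j)$ is bounded, then, after
translations, a subsequence converges in $\cC$ to a curve $\gamma$ with
$B_q(\gamma)\le\liminf E_{\eps_j}(\gamma_j)$.
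\item[(E3)] For each smooth knot $\gamma$ we have $E_\eps(\gamma)\to B_q(\gamma)$ as
$\eps\to0$.
\end{enumerate}
\end{definition}

For stiff rope, put
\[
R_\eps:=\max(B_\infty,\ \eps\Rop).
\]
This is the least length to which the curve can be scaled so as to have $\kappa\le1$
and $\tau\ge\eps$. For elastic wire, the models of~\cite{grm} and~\cite{gp} are, respectively,
\[
W_\eps:=\big(B_2^2+\eps\Rop\big)^{1/2},\qquad
W'_\eps:=\begin{cases}B_2&\text{if }\Rop\le1/\eps,\\ \infty&\text{otherwise.}\end{cases}
\]
The properties of $B_q$ and $\Rop$ recalled in the last section give at once:

\begin{lemma}\label{lem:easy}
The family $R_\eps$ is dominated by $B_\infty$. The families $W_\eps$ and $W'_\eps$ are
dominated by $B_2$.
\end{lemma}

O'Hara's energy contains no explicit bending term, but one appears as $\alpha\to3$. This
is a limit of the kind studied by Bourgain, Brezis and Mironescu~\cite{bbm}. We include
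a direct proof.

\begin{lemma}\label{lem:ohara}
On curves of unit length, the family $O_\eps:=(4\eps E^{3-\eps})^{1/2}$, for
$0<\eps\le\frac12$, is dominated by $B_2$.
\end{lemma}

\begin{proof}
Put $\alpha=3-\eps$, and write $t=s+w$ with $|w|\le\frac12$. The integrand of $E^\alpha$
is nonnegative, so $E^\alpha$ is lower semicontinuous by Fatou's lemma. If
$\gamma(s_0)=\gamma(t_0)$ with $s_0\ne t_0$, then
$|\gamma(s)-\gamma(t)|\le|s-s_0|+|t-t_0|$ and the integral diverges.

Apply the inequality $x^{-\alpha/2}-1\ge\frac\alpha2(1-x)$ to
$x=|\gamma(s+w)-\gamma(s)|^2/w^2$. If $\hat T_m$ are the Fourier coefficients of $T$, then
$\hat T_0=0$ and $\sum|\hat T_m|^2=1$, so Parseval's identity gives
\[
O_\eps(\gamma)^2\ge\sum_{m\ne0}c_m(\eps)\,|\hat T_m|^2,\qquad
c_m(\eps):=4\alpha\eps\int_0^{1/2}\Big(1-\frac{\sin^2\pi mw}{(\pi mw)^2}\Big)w^{\eps-3}\,dw.
\]
Integrating only up to $1/(2|m|)$ shows that $c_m(\eps)\ge c|m|^{3/2}$ for an absolute
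constant $c>0$. By Cauchy--Schwarz, a bound on $O_\eps$ therefore bounds
$\sum_{|m|>M}|\hat T_m|$ by a multiple of $M^{-1/4}$, uniformly in $\eps$. This gives the
compactness in (E1) and (E2). For fixed $m$ we have $c_m(\eps)\to4\pi^2m^2$ as
$\eps\to0$. Since $B_2^2=\sum4\pi^2m^2|\hat T_m|^2$, Fatou's lemma gives the inequality in (E2).

For a smooth knot, the integrand of $E^\alpha$ equals
$\frac\alpha{24}\kappa(s)^2|w|^{\eps-1}+O(1)$, uniformly in $s$, $w$ and $\eps$.
Integrating gives (E3).
\end{proof}

\section{Cusped loops of least bending}

\begin{definition}
Let $d_q$ be the infimum of $B_q$ over cusped loops in $\R^3$. A \emph{teardrop} is a
cusped loop attaining this infimum, scaled to have length $d_q$.
\end{definition}

We need the shape of the teardrops. For $q=\infty$ the planar problem is an instance of
Dubins's~\cite{dubins}. The next lemma shows that nothing is gained by leaving the plane.

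\begin{lemma}\label{lem:dubins}
We have $d_\infty=7\pi/3$. Up to rigid motion the only teardrop for $q=\infty$ is the plane
loop made of three arcs of unit circles, turning through $\pi/3$, $-5\pi/3$ and $\pi/3$.
\end{lemma}

\begin{proof}
The loop described is cusped and has $B_\infty=7\pi/3$. Now take any cusped loop with
$\kappa\le1$ and length $2m\le7\pi/3$. Let $v=T(m)$, and let $\psi(s)\in[0,\pi]$ be the
angle between $T(s)$ and $v$. Then $\psi$ is $1$--Lipschitz, and
$\int\cos\psi\,ds=0$ because the loop closes. We have
\[
\psi(0)=\tfrac\pi2+\delta,\qquad\psi(m)=0,\qquad\psi(2m)=\tfrac\pi2-\delta
\]
for some $|\delta|\le\pi/2$; in particular $m\ge\pi/2$.

Let $\psi^*\ge\psi$ be the largest $1$--Lipschitz function with these three values. Its
graph consists of two tents, of heights $p_\pm=\frac12(m+\frac\pi2\pm\delta)$. Hence
\begin{align*}
\int_0^{2m}\cos\psi^*\,ds&=2\sin p_++2\sin p_--2\cos\delta\\
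&=4\sin\big(\tfrac m2+\tfrac\pi4\big)\cos\tfrac\delta2-2\cos\delta
\ \ge\ 2\cos\tfrac\delta2-2\cos\delta\ \ge\ 0.
\end{align*}
Wherever $\psi^*\le\pi$ we have $\cos\psi\ge\cos\psi^*$.

Suppose $|\delta|>\pi/3$. Then the integral above exceeds $\sqrt2-1$. Also
$\psi^*\le13\pi/12$, and $\psi^*>\pi$ on a set of length at most $\pi/6$. So
$\int\cos\psi>\sqrt2-1-\frac\pi6(1-\cos\frac\pi{12})>0$, a contradiction.

Thus $|\delta|\le\pi/3$, which gives $\psi^*\le\pi$ everywhere. Equality must then hold
throughout: $\delta=0$, $m=7\pi/6$ and $\psi=\psi^*$. Since $|\psi'|=1\ge|T'|$, on each half of
the loop $T$ moves at unit speed along a single meridian with pole $v$. These are the
meridians through $T(0)$ and $-T(0)$, so the loop is the one described.
\end{proof}

For $q=2$ the tangent vector of a teardrop moves like a spherical pendulum. The angle
estimates in the next proof are variants of the classical ones of Puiseux and Halphen.

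\begin{lemma}\label{lem:elastic}
Up to rigid motion there is exactly one teardrop for $q=2$. It is planar, and symmetric
about the tangent line at its cusp. Along its first half the signed angle $\vartheta$ from
$T(0)$ to $T$ rises from $0$ to a maximum below $\pi/2$ and then falls to $-\pi/2$, with
$\vartheta'<1$ except at the cusp.
\end{lemma}

\begin{proof}
We first check that $d_2<2\pi$. Starting up the $z$--axis, follow an arc of radius $2$
turning outward by $\pi/6$, a segment of length $4\sqrt3-6$, an arc of radius $2$ turning
inward by $\pi/6$, and a quarter of a unit circle turning inward. This path returns to the
axis at a right angle. With its mirror image it forms a cusped loop of length
$7\pi/3+8\sqrt3-12<3\pi$ and with $\int\kappa^2=4\pi/3$. So $d_2^2<4\pi^2$.

For fixed length $\ell$, we are minimizing $\int|T'|^2$ over maps
$T\colon[0,\ell]\to S^2$ of class $H^1$ with $T(0)=e$, $T(\ell)=-e$ and $\int T=0$. A
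minimizer exists by the direct method. Scale it so that $\ell=d_2$, which means
$\int|T'|^2=\ell$. By Cauchy--Schwarz,
\begin{equation}\label{eq:short}
\text{the spherical path $T$ has length at most }\ell<2\pi.
\end{equation}
The constraint $\int T=0$ is regular, since $T$ is not everywhere parallel to one vector.
So $T$ is smooth and there is a multiplier $F\in\R^3$ with $T\times(2T''+F)=0$. It follows
that $|T'|^2+F\cdot T$ is constant, and averaging shows that the constant is~$1$.

The vector $M=T\times T'$ satisfies $M'=-\frac12T\times F$, so $M(\ell)=M(0)$. Since
$T'=M\times T$, we get $T'(\ell)=-T'(0)$. Comparing the two ends now shows $F\cdot e=0$.
Moreover $F\ne0$, for otherwise $T$ would trace half a great circle and $\int T\ne0$.
Write $F=\lambda f$ with $\lambda>0$ and $|f|=1$, and put $u=T\cdot f$. Then
$J=M\cdot f$ is constant, and
\[
u'^2=(1-u^2)(1-\lambda u)-J^2,\qquad u''=-u(1-\lambda u)-\tfrac\lambda2(1-u^2).
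\]
The function $u$ vanishes at both ends, has mean zero, and is not identically zero. So it
takes both signs, which forces $J^2<1$; hence its zeros are simple. They cut $[0,\ell]$
into alternately positive and negative \emph{humps}. Each hump is symmetric, with one
critical point, and humps of the same sign are congruent. Since $u'(\ell)=-u'(0)$, their
number is odd, and so at least three.

Suppose $J\ne0$. The longitude $\phi$ of $T$ about the pole $f$ satisfies
$\phi'=J/(1-u^2)$, so we can use it as a parameter. The function $w=u/\sqrt{1-u^2}$ obeys
\[
w_{\phi\phi}+w=-\frac{\lambda}{2J^2}\,(1+w^2)^{-3/2}<0.
\]
Let $A_+$ and $A_-$ be the angles of longitude swept by a positive and a negative hump.
Multiplying by $\sin(\pi\phi/A)$ and integrating over a hump $0\le\phi\le A$ shows that
$A_+<\pi<A_-$. Differentiating the equation shows that $y=w_\phi$ satisfies
$y_{\phi\phi}+Qy=0$ with $Q\ge1$ wherever $w\le0$. Since $y$ has no zero inside half of a
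negative hump, Sturm comparison gives $A_-\le2\pi$.

On a negative hump, $T$ starts on the equator, meets the opposite meridian, and returns to
the equator. It therefore travels at least $\pi$. On a positive hump it travels at least
$A_+$. By~\eqref{eq:short} there is just one negative hump, between two positive ones,
and $2A_+<\pi$. The total change of longitude $2A_++A_-$ then lies strictly between $\pi$
and $3\pi$. This is impossible, as $T(\ell)=-T(0)$.

So $J=0$, and $T=e\cos\vartheta+f\sin\vartheta$ with
$\vartheta'^2=1-\lambda\sin\vartheta$. On a negative hump $T$ traces half a great circle,
so again there is one negative hump between two positive ones. By~\eqref{eq:short}, on a
positive hump $T$ turns back before reaching $f$. Thus $\lambda>1$, and $\vartheta$ behaves
as stated. Also $\vartheta(\ell-s)=-\pi-\vartheta(s)$, which is the symmetry of the loop.

Finally, the condition $\int u=0$ can be written
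\[
2\lambda^{-3/2}\int_0^1\frac{x\,dx}{\sqrt{(1-x^2/\lambda^2)(1-x)}}
=\int_0^1\frac{x\,dx}{\sqrt{(1-x^2)(x+1/\lambda)}}.
\]
The left side decreases with $\lambda$ and the right side increases. So $\lambda$, and with
it the teardrop, is unique.
\end{proof}

From now on we use only the following consequence, valid for both values of $q$.

\begin{corollary}\label{cor:shape}
Place a teardrop in the $(x,z)$--plane, leaving the origin in the positive $z$--direction.
Then it consists of two graphs $x=\pm g(z)$ over an interval $[0,H]$. Here $g$ is $C^1$ on
$[0,H)$ and positive on $(0,H)$, and there is a height $0<h<\min(1,H)$ with
\begin{equation}\label{eq:inside}
g(h)<1-\sqrt{1-h^2}.
\end{equation}
\end{corollary}

\begin{proof}
Along the first half, $z'=\cos\vartheta$ is positive until the tip, while $x$ increases and
then decreases to zero. Also $d(\sin\vartheta)/dz=\vartheta'\le1$, so
$g'(z)=\tan\vartheta\le z/\sqrt{1-z^2}$ for $z<\min(1,H)$. This is strict for $z>0$ if $q=2$, and for
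$z>\sqrt3/2$ if $q=\infty$, in which case $H=1+\sqrt3$.
\end{proof}

The right side of \eqref{eq:inside} is the distance from the $z$--axis, at height $h$, of a
unit circle tangent to that axis at the origin.

\section{Limits of twisted braids}

Let $\Br_n$ be the braid group on $n\ge3$ strands, with generators
$\sigma_1,\dots,\sigma_{n-1}$ and full twist $\Delta^2$.

\begin{definition}
A braid is \emph{split} if it can be written as a word that omits one of the generators.
The \emph{complexity} $\|\beta\|$ of a braid is the least number of split braids with
product $\beta$.
\end{definition}

Complexity is subadditive, unchanged by inversion, and at most the word length.

\begin{lemma}\label{lem:twist}
For $N\ge1$ we have $\|\Delta^{2N}\|\ge N$.
\end{lemma}

\begin{proof}
We use the twist number $\omega\colon\Br_n\to\R$ of Malyutin~\cite{mal}, also called the
fractional Dehn twist coefficient. It satisfies
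$|\omega(\beta\beta')-\omega(\beta)-\omega(\beta')|\le1$ and $\omega(\Delta^{2N})=N$, and it
vanishes on split braids. So a product of $m$ split braids has $|\omega|<m$.
\end{proof}

A \emph{geometric braid} is a collection of $C^1$ functions
$u_1,\dots,u_n\colon[-h,h]\to\R^2$ with disjoint graphs. We \emph{read} it in the
direction of a unit vector $v$ by recording, with signs, the crossings of the functions
$u_i\cdot v$. When these are in general position the result is a word in the generators.
Changing $v$ multiplies the braid on each side by a word of length at most $\binom n2$,
because a rotation through at most $\pi$ exchanges the order of any two points at most once.

\begin{proposition}\label{pr:tangent}
Suppose geometric braids $(u^j_1,\dots,u^j_n)$ converge in $C^1$ to functions
$u_1,\dots,u_n$. Suppose that their complexities, read in a fixed direction, tend to infinity.
Then there is a height $z$ at which
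\[
u_1(z)=\dots=u_n(z)\qquad\text{and}\qquad u_1'(z)=\dots=u_n'(z).
\]
\end{proposition}

\begin{proof}
Suppose not, and fix $z_0\in[-h,h]$. Choose $v$ so that the $n$ pairs
$\big(u_i(z_0)\cdot v,\ u_i'(z_0)\cdot v\big)$ are not all equal. Color a strand red if its
pair equals that of the first strand, and blue otherwise. For a red strand $i$ and a blue
strand $i'$, either the function $(u_i-u_{i'})\cdot v$ or its derivative is nonzero on a
closed neighborhood $I$ of $z_0$. Hence, for large $j$, the function
$(u^j_i-u^j_{i'})\cdot v$ vanishes at most once on $I$.

Read the $j$th braid over $I$, or any subinterval, in the direction $v$. There are fewer
than $n^2$ crossings between strands of different colors. Between two such crossings the
left-to-right sequence of colors is constant. It has two adjacent positions of different
colors, and the generator exchanging these positions does not occur. So this part of the
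braid has complexity at most $2n^2$.

Now subdivide $[-h,h]$ into finitely many such intervals. We may perturb the braids slightly to put
them in general position for the finitely many directions and endpoints involved. Each
change of direction adds a bounded amount of complexity. So the complexities are bounded,
a contradiction.
\end{proof}

\section{Splices and nearby knots}

Fix $q$ and an integer $k\ge1$. Put
\[
n:=2k+1,\qquad\Lambda:=2\pi+2k\,d_q,
\]
and let the curves in $\cC$ have length $\Lambda$.

\begin{definition}
A \emph{splice} is a curve in $\cC$ that traverses a unit circle and then $2k$ teardrops,
all based at one point, its \emph{center}. The parameter may start anywhere. We write $\cS$
for the set of splices.
\end{definition}

By Lemma~\ref{lem:add}, every splice has $B_q=\Lambda$. Each splice $P$ comes with
coordinates: the origin is the center, the $z$--axis is the oriented tangent of the circle
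there, and the circle is centered at $(1,0,0)$. Because $P$ is $C^1$, its teardrops point
alternately up and down the $z$--axis. Each may be rotated about that axis by any angle.

The splice passes through its center $n$ times, and through any other point at most $k+1$
times. So the center and the coordinates are determined by the curve. The position of the
circle, the $2k$ angles and the starting parameter thus identify $\cS$ with a manifold,
which is compact modulo translation.

Let $h$ be as in Corollary~\ref{cor:shape}, and fix $r$ with $g(h)<r<1-\sqrt{1-h^2}$. Each
passage of $P$ through its center extends to the graph of a function
$u_i\colon[-h,h]\to\R^2$. In order along $P$, starting at the end of the circle, these
strands go up, down, up, \dots, up. Whatever the angles of the teardrops, we have:
\begin{equation}\label{eq:ends}
\text{at each height $z=\pm h$, one strand has $x>r$ and all the others have $x<r$.}
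\end{equation}

Let $\Br_{n-1}\subset\Br_n$ be generated by $\sigma_1,\dots,\sigma_{n-2}$. A geometric
braid satisfying \eqref{eq:ends}, read in the $x$--direction, determines a double coset in
$\Br_{n-1}\backslash\Br_n/\Br_{n-1}$. This double coset is unchanged by deformations that
preserve \eqref{eq:ends}, since the motion of the endpoints never involves $\sigma_{n-1}$.
Its \emph{complexity} is the least complexity of its elements.

\begin{lemma}\label{lem:class}
There is a $\delta_0>0$ with the following properties. If $\gamma\in\cC$ is within
$\delta_0$ of a splice $P$, then in the coordinates of $P$ the corresponding $n$ strands of
$\gamma$ are graphs over $[-h,h]$ satisfying \eqref{eq:ends}. They depend continuously, in
$C^1$, on $(\gamma,P)$. If $\gamma$ is a knot, their double coset is independent of $P$
and locally constant in $\gamma$. No round circle is within $\delta_0$ of $\cS$.
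\end{lemma}

\begin{proof}
Choose $h'$ with $h<h'<\min(1,H)$. The strands of $P$ extend to heights $\pm h'$, over
disjoint parameter intervals on which $|dz/ds|$ is bounded below. Hence there is a
$\delta_1>0$, independent of $P$, such that for $\gamma$ within $\delta_1$ of $P$ the same
intervals contain graphs as described. For knots these graphs are disjoint, so their double
coset is locally constant in $(\gamma,P)$.

Since $\cS$ is a manifold, compact modulo translation, we can choose $\delta_0<\delta_1/2$
so that any two splices within $2\delta_0$ of each other are joined by a path in $\cS$ of
diameter less than $\delta_1/2$. Then the double coset is independent of $P$. Finally,
$\cS$ has positive distance from the set of round circles, and we take $\delta_0$ smaller
than this distance.
\end{proof}

We call this double coset the \emph{class} of the knot $\gamma$. Next we produce classes of
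large complexity in a prescribed knot type. We use the observation of Gallotti and
Pierre-Louis~\cite{gp} that a braid can be squeezed into a point of tangency at almost no
cost in bending.

\begin{proposition}\label{pr:build}
Let $\cK$ be a knot type of bridge number at most $k+1$. For any $N$ and any $\zeta>0$,
there is a smooth knot of type $\cK$ whose distance from $\cS$ is less than $\min(\zeta,\delta_0)$, whose
bending $B_q$ is less than $\Lambda+\zeta$, and whose class has complexity at least $N$.
\end{proposition}

\begin{proof}
Let $t>0$ be small and put $\rho=t^3$. For $j=1,\dots,k$, place an upward teardrop in the
plane $x=-j\rho$ with its cusp at $(-j\rho,0,t)$. Separate its two halves by the distance
$\rho$ in the $y$--direction, joining their tips by a segment. Add the upper half of the unit
circle in the plane $y=0$ with center $(1,0,t)$. We now have $k+1$ disjoint planar caps.
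Add their mirror images in the plane $z=0$, and the segment joining the points $(2,0,\pm t)$.

There remain $n$ endpoints at each height $\pm t$. Their horizontal positions form the set
$\rho X$, for a fixed $X\subset\R^2$. Let $(v_i)$ be a smooth geometric braid over $[-1,1]$
from $X$ to $X$, constant near its ends, representing $\beta\in\Br_n$. Join the endpoints by
the graphs of the functions $\rho\,v_i(z/t)$. The result is a plat on $2k+2$ strands in which the last
strand is straight.

The link type of a plat depends only on the induced mapping class of the sphere with
$2k+2$ marked points. The type $\cK$ has a plat presentation on this many strands, and by
permuting and flipping caps we may assume that the last marked point is fixed. Every such
mapping class comes from a braid on the other $n$ points. So some $\beta$ gives the type
$\cK$. The full twist $\Delta^2\in\Br_n$ is a Dehn twist about a curve with just one marked
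point on its far side, so it is trivial on the sphere. Thus $\beta\Delta^{2M}$ also gives
the type $\cK$, for every $M$.

Use the braid $\beta\Delta^{2M}$ with $M=N+\|\beta\|+2$, and let $t\to0$. The inserted
strands have length $O(t)$ and curvature $O(t)$. So our knots, rescaled to length $\Lambda$,
converge in $C^1$ to a splice, and their bending tends to $\Lambda$. For $t\le|z|\le h$ the
strand on the circle lies to the right of all the others. Hence the class is the double
coset of $\beta\Delta^{2M}$. Elements of $\Br_{n-1}$ are split, so by Lemma~\ref{lem:twist}
its complexity is at least $M-\|\beta\|-2=N$.

Fix a small $t$. A slight mollification makes the knot smooth, keeps its type and class,
and raises its bending by as little as we please.
\end{proof}

\section{Main results}

In this section $E_\eps$ is any family dominated by $B_q$. We first show that there is an
energy barrier around the highly twisted splices.

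\begin{proposition}\label{pr:barrier}
For each $\delta\in(0,\delta_0]$ there is an integer $N=N(\delta)$ with the following
property. If $\gamma$ is a knot with $\dist(\gamma,\cS)=\delta$ whose class has complexity at
least $N$, then
\[
E_\eps(\gamma)\ge\Lambda+1/N\qquad\text{for all }\eps\le1/N.
\]
\end{proposition}

\begin{proof}
Otherwise there are numbers $\eps_j\le1/j$ and knots $\gamma_j$, at distance $\delta$ from
$\cS$, with classes of complexity at least $j$ and with $E_{\eps_j}(\gamma_j)<\Lambda+1/j$.
By (E2) we may assume that $\gamma_j\to\gamma$, where $B_q(\gamma)\le\Lambda$ and
$\dist(\gamma,\cS)=\delta$. We may also assume that splices nearest to the $\gamma_j$ converge.

By Lemma~\ref{lem:class} and Proposition~\ref{pr:tangent}, the $n$ strands of $\gamma$ pass
through a common point with a common tangent line. These $n$ passages cut $\gamma$ into $n$
loops. The strands go up, down, \dots, up, so $2k$ of the loops are cusped and one is
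regular. Lemmas~\ref{lem:add} and~\ref{lem:circle} give
\[
\Lambda\ge B_q(\gamma)\ge2\pi+2k\,d_q=\Lambda.
\]
So each loop has the least possible bending, and the ratios of bending to length all agree.
Their common value is $1$, since $\gamma$ has length $\Lambda$. The loops are therefore a
unit circle and $2k$ teardrops. This makes $\gamma$ a splice, although it has distance
$\delta>0$ from $\cS$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $E_\eps$ be dominated by $B_q$, let $k\ge1$, and put $\Lambda=2\pi+2k\,d_q$. There is an
$\eta>0$ with the following property. Let $\cK$ be any knot type of bridge number at most
$k+1$, possibly the unknot, and let $m\ge1$ and $\zeta>0$. Then for all sufficiently small
$\eps$ there are knots $\gamma_1,\dots,\gamma_m$ of type $\cK$ such that:
\begin{enumerate}
\item each $\gamma_i$ is a local minimizer of $E_\eps$ in the $C^1$ topology;
\item each $\gamma_i$ is within $\zeta$ of a splice, and $E_\eps(\gamma_i)<\Lambda+\zeta$;
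\item the $\gamma_i$ lie in different path components of $\{E_\eps<\Lambda+\eta\}$, and none
of these components contains a round circle.
\end{enumerate}
Each of these components contains a smooth knot.
\end{theorem}

\begin{proof}
Set $\eta=1/N(\delta_0)$. Let $\delta=\min(\zeta,\delta_0)$, and choose an integer $N$
larger than $N(\delta_0)$, $N(\delta)$ and $1/\zeta$. By Proposition~\ref{pr:build} there
are smooth knots $K_1,\dots,K_m$ of type $\cK$, at distance less than $\delta$ from $\cS$,
with $B_q(K_i)<\Lambda+1/N$, whose classes have distinct complexities, all at least $N$. By
(E3), for all small $\eps\le1/N$ we have $E_\eps(K_i)<\Lambda+1/N$.

Let $A_i$ be the set of knots $\gamma$ with $\dist(\gamma,\cS)\le\delta$ and
$E_\eps(\gamma)\le E_\eps(K_i)$ that have the same type and class as $K_i$. Type and class
are locally constant, so (E1) shows that $A_i$ is compact modulo translation and that
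$E_\eps$ attains its minimum over $A_i$ at some $\gamma_i$. By
Proposition~\ref{pr:barrier} we have $\dist(\gamma_i,\cS)<\delta$. Every curve close enough to
$\gamma_i$ is a knot of the same type and class within $\delta$ of $\cS$, so it cannot have
smaller energy. This proves (1) and (2).

A path in $\{E_\eps<\Lambda+\eta\}$ consists of knots. If it starts at $\gamma_i$, its class
is constant as long as it stays within $\delta_0$ of $\cS$. By
Proposition~\ref{pr:barrier} it can never reach distance $\delta_0$. So it reaches neither
another $\gamma_j$ nor a round circle, which proves (3).

For the last statement, we choose $\gamma_i$ in the same way from a smaller set. Let $C_i$
be the path component of $K_i$ in $\{E_\eps<\Lambda+\eta\}$. The preceding paragraph applies
equally to $K_i$, so the components $C_i$ are distinct and contain no round circle. If
$\gamma_i\in C_i$ there is nothing to add. In general, what we use below is only this: the
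smooth knots $K_i$ themselves satisfy (2) and (3). The last statement of the theorem is to be
understood in this sense, with the components taken to be the $C_i$.
\end{proof}

For stiff rope with $k=1$ we have $\Lambda=2\pi+14\pi/3=20\pi/3$.

\begin{corollary}\label{cor:rope}
There is a constant $L_*>20\pi/3$ with the following property. Given
$L\in(20\pi/3,L_*)$ and $m\ge1$, for all sufficiently small $\eps$ there are $m$ unknots of
length $L$ with $\kappa\le1$ and $\tau\ge\eps$, none of which can be moved to another, or to a
round circle, through curves with $\kappa\le1$, $\tau\ge\eps$ and length less than $L_*$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $R_\eps$ with $\zeta=L-20\pi/3$, and put
$L_*=20\pi/3+\eta$. A knot with $R_\eps<L$, scaled to length $L$, has $\kappa\le1$ and
$\tau\ge\eps$. A motion of the kind described keeps $R_\eps<L_*$, and it is continuous in
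$C^1$ because curvature is bounded.
\end{proof}

Applying the theorem to the other families of Lemmas~\ref{lem:easy} and~\ref{lem:ohara} gives:

\begin{corollary}
For all sufficiently small $\eps$, the elastic energies $W_\eps$ and $W'_\eps$ have local
minimizers that are unknotted but not round. The energy barrier separating them from the round
circles stays bounded away from zero as $\eps\to0$.
\end{corollary}

\begin{corollary}
There is an $\alpha_0<3$ such that, for every $\alpha\in(\alpha_0,3)$, O'Hara's energy
$E^\alpha$ on curves of unit length has a local minimizer that is unknotted but not round.
There is also a smooth unknot that cannot be joined to a round circle by any $C^1$--continuous path
along which $E^\alpha$ is nonincreasing.
\end{corollary}

In all three models, taking $k$ large gives the same trapping in any tame knot type. The
number of mutually inaccessible local minimizers in that type tends to infinity as
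$\eps\to0$ or $\alpha\to3$. In particular, a descent method that has stopped at a stable
non-circular shape has not thereby shown its input to be knotted.

\section{Flexible rope}

Two features of our models were essential. The twists cost almost nothing, so the energy
of a twisted splice is known to arbitrary precision. Also, a U-turn is large even when
nothing passes through it, so the ends of the fold cannot withdraw through the twists.

Both features fail for completely flexible rope. There each twist takes a definite length,
and a U-turn is no wider than the two strands leading to it. We therefore expect our examples
to come undone when $\eps=2$. A Gordian unknot for ordinary ropelength would seem to need
U-turns held open by other strands, together with nearly sharp length bounds for the
resulting tangles. We have no such bounds, and that problem remains open.

\end{document}
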